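\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{indentfirst}
\usepackage{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{\def\rep@title{#2 \ref{##1}}\begin{rep@theorem}}{\end{rep@theorem}}}
\makeatother

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HCn}{{\rm H}_\C^n}
\newcommand{\HCd}{{\rm H}_\C^2}
\newcommand{\PU}{{\rm PU}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Ht}{{\rm ht}}
\newcommand{\Qst}{Q_{\rm st}}
\newcommand{\Qsst}{Q_{\rm sst}}

\newtheorem{thm}{Theorem}
\newreptheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{question}{Question}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\Box$\vspace{.5cm}}

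\newcommand{\cuspedthm}{Let $\Gamma$ be a non-cocompact lattice in $\PU(n,1)$, $n\geqslant 2$, with quadratic trace field. Then every rational point of $\partial_\infty\HCn$ is fixed by a parabolic or a loxodromic element of $\Gamma$. Moreover there is a finite (possibly empty) collection of proper complex subspaces $B_1,\dots,B_m$ of $\HCn$, the stabilizer of each $B_i$ acting on it as an arithmetic lattice with trace field $\Q$, such that the cusps of $\Gamma$ are exactly:
\begin{itemize}
\item[(a)] the rational points which lie on no $\Gamma$-translate of any $\partial_\infty B_i$, and
\item[(b)] the $\Gamma$-translates of the $\Q$-rational points of the $\partial_\infty B_i$.
\end{itemize}}

\newcommand{\compactthm}{Let $\Gamma$ be a cocompact non-arithmetic lattice in $\PU(2,1)$ of the first type, with quadratic trace field. Then $\Gamma\backslash\HCd$ contains a closed totally geodesic complex curve which is arithmetic with trace field $\Q$. In fact the rational points are dense in $\partial_\infty\HCd$, and each of them is an endpoint of a lift of a closed geodesic lying on one of finitely many such curves.}

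\newcommand{\dmthm}{Let $\Gamma_\mu<\PU(n,1)$ be the Deligne--Mostow lattice with weights
$$\mu=\tfrac{1}{12}(4,4,4,5,7),\qquad \tfrac{1}{12}(3,3,3,7,8)\qquad\mbox{or}\qquad \tfrac{1}{12}(3,3,3,3,7,5).$$
A rational point of $\partial_\infty\HCn$ is a cusp of $\Gamma_\mu$ if and only if it is not on the boundary of a mirror lying over one of the divisors $x_i=x_{n+3}$, $i\leqslant n+1$.}

\title{Rational points and cusps of non-arithmetic\\ complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Leutbecher and McMullen showed that, for certain non-arithmetic Fuchsian groups with quadratic trace field, the cusps are exactly the rational points of the circle at infinity. We determine the cusps of every non-cocompact lattice in $\PU(n,1)$, $n\geqslant 2$, with quadratic trace field; all such lattices are non-arithmetic. Every rational point at infinity is a parabolic or loxodromic fixed point, and it is a cusp unless it lies over one of finitely many arithmetic totally geodesic submanifolds. We also show that a compact non-arithmetic complex hyperbolic surface of the first type with quadratic trace field must contain a Shimura curve. We make the answer explicit for three Deligne--Mostow lattices, including the non-arithmetic one in $\PU(3,1)$.
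\end{abstract}

\section{Introduction}

One of the oldest questions about a non-cocompact lattice asks which points at infinity are its \emph{cusps}, that is, fixed points of its parabolic elements. For ${\rm PSL}(2,\Z)$ the answer is $\Q\cup\{\infty\}$, by the Euclidean algorithm. For any arithmetic lattice, reduction theory identifies the cusps with the rational points at infinity (see \cite{Bo}). For instance, the cusps of the Picard modular group $\PU(2,1,\mathcal{O}_d)$ are the null lines defined over $\Q(i\sqrt d)$.

This description underlies much of what is known about the ends of arithmetic complex hyperbolic manifolds, such as Stover's bounds on their number \cite{St} and the work of McReynolds \cite{M} on their cross-sections. Paupert and Sell \cite{PS} found which arithmetic commensurability classes of complex hyperbolic surfaces contain a given Nil 3-manifold as a cusp cross-section. They also realized every Nil 3-manifold in a non-arithmetic class, using the cusp groups computed from explicit fundamental domains in \cite{DPP}. Such computations give one representative for each orbit of cusps, but they do not say which points at infinity belong to these orbits.

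Rational points still make sense without arithmeticity. Let $\Gamma$ be a lattice in $\PU(n,1)$ with $n\geqslant 2$. Its (adjoint) \emph{trace field} $k=\Q({\rm Tr}\,{\rm Ad}\,\Gamma)$ is a totally real number field, and $\Gamma$ determines a $k$-form $G$ of $\SU(n,1)$. We call a point of $\partial_\infty\HCn$ \emph{rational} if its stabilizer in $G$ is defined over $k$. Every cusp is rational. When $\Gamma$ is non-arithmetic it has infinite index in $G(\mathcal{O}_k)$, which is a lattice in a group of higher rank (\cite{BU}, \cite{BFMS}), and reduction theory says nothing about the converse.

\begin{question}
Let $\Gamma$ be a non-arithmetic lattice in $\PU(n,1)$.
\begin{enumerate}
\item[(a)] Which rational points are cusps of $\Gamma$?
\item[(b)] What are the remaining rational points, in terms of the geometry of $\Gamma\backslash\HCn$?
\end{enumerate}
\end{question}

When $n=1$ this question has a long history. Leutbecher \cite{L} showed that, for the Hecke groups with quadratic invariant trace field, all rational points are cusps. McMullen proved the same for lattice Veech groups \cite{Mc1}, and in \cite{Mc2} he explained the phenomenon by a descent on heights, covering the triangle groups $\Delta(p,q,\infty)$ with quadratic invariant trace field. The statement fails for Hecke groups with fields of larger degree (see \cite{AS}). As far as we know, the cusps have not been characterized in this way for any non-arithmetic lattice in $\PU(n,1)$ with $n\geqslant 2$.

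In this paper we answer both parts of the question for all cusped lattices with quadratic trace field, in every dimension $n\geqslant 2$. No fundamental domain, generating set or modular interpretation is assumed.

\begin{thm}\label{cusped}
\cuspedthm
\end{thm}

Here the $\Q$-rational points of $\partial_\infty B_i$ are those which are rational for the lattice acting on $B_i$. Theorem~\ref{cusped} applies to the non-arithmetic lattices in $\PU(3,1)$ of Deligne--Mostow \cite{DM} and Deraux \cite{Der}, both of which have trace field $\Q(\sqrt3)$. It also applies to the lattices $\Gamma(6,1/6)$, $\mathcal{S}(p,\sigma_1)$ and $\mathcal{S}(p,\overline{\sigma_4})$, $p=4,6$, used in \cite{PS}.

Secondly, the argument says something when there are no cusps at all. Bader--Fisher--Miller--Stover \cite{BFMS} and Baldi--Ullmo \cite{BU} proved that a non-arithmetic complex hyperbolic manifold has only finitely many maximal complex totally geodesic submanifolds. We obtain an existence theorem in the opposite direction. We say that $\Gamma$ is \emph{of the first type} if $G$ is the special unitary group of a Hermitian form over a field. For $n=2$ this holds whenever $\Gamma$ contains a complex reflection.

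\begin{thm}\label{compact}
\compactthm
\end{thm}

Finally, we locate the exceptional points in three examples. The notation is recalled in Section~\ref{dm}; the quotient $\Gamma_\mu\backslash\HCn$ is a space of configurations $(x_1,\dots,x_{n+3})$ of points on the projective line.

\begin{thm}\label{examples}
\dmthm
\end{thm}

In all three cases the rational points are the null lines defined over $\Q(e^{2\pi i/12})$. The first lattice is commensurable to $\Gamma(6,1/6)$. The second is cocompact, so \emph{every} rational point lies on the boundary of one of these mirrors. The third is the non-arithmetic Deligne--Mostow lattice in $\PU(3,1)$. Its exceptional mirrors do contain rational points, so the direct analogue of Leutbecher's theorem is false in higher dimensions and the subspaces $B_i$ cannot be omitted from Theorem~\ref{cusped}.

The idea of playing the Schwarz lemma against a height, along a geodesic ray, is due to McMullen \cite{Mc2}; see also \cite{SW} for the Schwarz lemma applied to traces, and \cite{Mc3} for compact curves. Two further ingredients are needed when $n\geqslant 2$. The first is a holomorphic map to which the Schwarz lemma can be applied. It was constructed by Cohen--Wolfart \cite{CW} for the Deligne--Mostow lattices, and for compact surfaces it comes from a theorem of Langer--Simpson \cite{LS}. For cusped lattices we derive it from the Hodge theory of \cite{BU}, \cite{BFMS} and \cite{Sch}. The second concerns the case of equality. A holomorphic self-map of the disk is either an isometry or a strict contraction, but in higher dimensions a map can be isometric along some complex lines only. We show that the lines on which the descent stalls project to closed arithmetic curves.

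The method needs the trace field to be quadratic, and we prove nothing for fields of larger degree. Nor do we decide whether non-arithmetic lattices exist when $n\geqslant4$.

Section~\ref{background} collects what we need on complex hyperbolic space, trace fields, the conjugate period map and Deligne--Mostow lattices. The three theorems are proved in Section~\ref{results}.

\section{Geometric background}\label{background}

\subsection{Complex hyperbolic geometry}\label{geometry}

Our reference for the standard facts below is \cite{Go}.

\medskip

{\bf Symmetric spaces and norms:} Let $U$ be a complex vector space with a Hermitian form $h$ of signature $(p,q)$, $p,q\geqslant1$. We write $D(U)$ for the complex manifold of $q$-dimensional negative definite subspaces of $U$. Each $x\in D(U)$ splits a vector as $v=v^++v^-$ with $v^-\in x$ and $v^+\in x^\perp$, and defines a Hermitian norm
$$|v|_x^2=h(v^+,v^+)-h(v^-,v^-).$$
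If $v$ is null then the two terms contribute equally, so by the Cauchy--Schwarz inequality
\begin{equation}\label{nullnorm}
|v|_x^2=2\max_{0\neq s\in x}\frac{|h(s,v)|^2}{-h(s,s)}.
\end{equation}

In signature $(n,1)$ we have $D(U)=\HCn$, and $\partial_\infty\HCn$ is the set of null lines. A \emph{complex subspace} of $\HCn$ is a subset $D(U')$, where $U'\subset U$ has signature $(m,1)$ with $m\geqslant1$. It is a \emph{complex line} if $m=1$. We scale the distance $d$ so that complex lines have curvature $-1$. If $v$ is null and $z'$ lies on the geodesic ray from $z$ to $[v]$, then
\begin{equation}\label{decay}
|v|_{z'}^2=e^{-d(z,z')}\,|v|_z^2 .
\end{equation}
This ray is contained in the complex line through $z$ and $[v]$.

\medskip

{\bf Cusps:} The stabilizer of a cusp $[v]$ of a lattice $\Gamma<\PU(n,1)$ is virtually a lattice in the Heisenberg group. In particular it contains non-trivial \emph{vertical translations} $x\mapsto x+it\,h(x,v)v$, $t \in \R$. These preserve every complex subspace having $[v]$ on its boundary. There is a locally finite $\Gamma$-invariant family of disjoint closed horoballs, one based at each cusp, such that $\Gamma$ acts cocompactly on the complement of their interiors. We call this complement the \emph{thick part}.

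\medskip

{\bf The Schwarz lemma:} We will use it in the following form.

\begin{lem}\label{schwarz}
Let $\Delta$ be a complex line, $f:\Delta\longrightarrow D(U)$ a holomorphic map, where $U$ has any signature $(p,q)$, and $v\in U$ a non-zero null vector. Then for all $z,z'\in\Delta$,
$$|v|^2_{f(z')}\leqslant e^{d(z,z')}\,|v|^2_{f(z)}.$$
If equality holds for some $z\neq z'$, then $v$ lies in a plane $\Pi\subset U$ of signature $(1,1)$ such that
$$f(y)=(f(y)\cap\Pi)\oplus(f(y)\cap\Pi^\perp)\quad\mbox{for all } y\in\Delta,$$
and $y\mapsto f(y)\cap\Pi$ is a biholomorphism from $\Delta$ to $D(\Pi)$.
\end{lem}

\Pf Identify $\Delta$ with the unit disk so that $z=0$. Put $U^-=f(0)$ and $U^+=f(0)^\perp$, and let $(\cdot\,,\cdot)$ be the inner product of the norm $|\cdot|=|\cdot|_{f(0)}$. Then $f(y)$ is the graph of a linear map $Z(y):U^-\longrightarrow U^+$ of operator norm less than 1, depending holomorphically on $y$, with $Z(0)=0$. The classical Schwarz lemma gives $\|Z(y)\|\leqslant|y|$.

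Scale $v$ so that $v=a+b$ with $a\in U^+$, $b\in U^-$ and $|a|=|b|=1$. Put $r=|y|$. By (\ref{nullnorm}),
$$|v|^2_{f(y)}=2\max_{s\in U^-,\,|s|=1}\frac{|(Z(y)s,a)-(s,b)|^2}{1-|Z(y)s|^2}\leqslant 2\,\frac{(1+r)^2}{1-r^2}=e^{d(0,y)}\,|v|^2_{f(0)}.$$

Suppose that equality holds at $y=z'\neq0$. The maximizing vector $s$ is then a multiple of $b$, and $|(Z(z')b,a)|=|z'|$. By the equality case of the classical Schwarz lemma, $(Z(y)b,a)=\varepsilon y$ for all $y$, with $|\varepsilon|=1$. Since $\|Z(y)\|\leqslant|y|$, this forces $Z(y)b=\varepsilon y\,a$ and $Z(y)^*a=\overline{\varepsilon y}\,b$. Hence $Z(y)$ maps the orthogonal complement of $b$ into that of $a$. The plane $\Pi=\C a\oplus\C b$ therefore splits $f(y)$, and $f(y)\cap\Pi=\C(b+\varepsilon y\,a)$. \EPf

Note that in the case of equality, $\Pi$ is spanned by the two components $v^\pm$ of $v$ with respect to $f(y)$, for any $y\in\Delta$.

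\subsection{Lattices and their trace fields}\label{lattices}

We rely on two general results. The first is Theorem~1.5 of \cite{BFMS} (see also Theorem~1.3.1 of \cite{BU}); the integrality comes from \cite{EG}.

\begin{thm}[\cite{BFMS}, \cite{BU}]\label{integral}
Let $\Gamma$ be a lattice in $\PU(n,1)$, $n\geqslant2$. Its trace field $k$ is a totally real number field, and the associated $k$-group $G$ is a special unitary group relative to a totally imaginary quadratic extension $E/k$. A finite-index subgroup of $\Gamma$ lifts to $G(\mathcal{O}_k)$. The lattice $\Gamma$ is arithmetic if and only if $G$ is compact at every real place of $k$ other than the given one.
\end{thm}

\begin{thm}[\cite{BFMS}, Corollary 1.2; \cite{BU}, Theorem 1.2.1]\label{finite}
A non-arithmetic finite-volume complex hyperbolic manifold of dimension at least 2 contains only finitely many maximal proper complex totally geodesic submanifolds of positive dimension.
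\end{thm}

Here submanifolds are properly immersed, and correspond to complex subspaces on which the stabilizer acts as a lattice.

\medskip

{\bf Lattices of the first type:} In general $G$ is the special unitary group of a Hermitian form over a central division algebra over $E$, of some degree $r$. The lattice is of the first type if $r=1$. Then $G=\SU(V,h)$ for a Hermitian space $V$ of dimension $n+1$ over $E$, and the rational points are the null $E$-lines of $V$.

A non-cocompact lattice is of the first type. Indeed it contains unipotent elements, so the form is isotropic. This gives a totally isotropic subspace of dimension $r$ in $\C^{n,1}$, and so $r=1$. Its cusps are rational, since the image of $T-1$ is an $E$-line for any vertical translation $T\neq1$ in $G(k)$. A lattice in $\PU(2,1)$ containing a complex reflection is also of the first type, because a non-central element of a division algebra of degree 3 has distinct eigenvalues.

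\medskip

{\bf Conventions:} From now on $\Gamma$ is non-arithmetic and of the first type, and $[k:\Q]=2$. We view $E$ as a subfield of $\C$, so that $\HCn=D(V\otimes_E\C)$, and we fix an embedding $\tau:E\longrightarrow\C$ which is not the identity on $k$. We write $V^\tau=V\otimes_{E,\tau}\C$, and use a superscript $\tau$ for the images of vectors, subspaces and linear maps. Since $\tau$ commutes with complex conjugation, $V^\tau$ carries a Hermitian form $h^\tau$. It is indefinite by Theorem~\ref{integral}.

These conventions cover every lattice in Theorem~\ref{cusped}: such a lattice has a rational null vector, so $h^\tau$ is indefinite and $\Gamma$ is non-arithmetic.

Our statements are unaffected by passing to a subgroup of finite index. We therefore assume that $\Gamma$ is a neat subgroup of $\SU(V,h)$ preserving an $\mathcal{O}_E$-lattice $\Lambda\subset V$. In particular $\Gamma$ is torsion-free and its parabolic elements are unipotent. We put $X=\Gamma\backslash\HCn$.

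\subsection{The conjugate period map}

The representation of $\Gamma$ on $V^\tau$ is Zariski-dense and rigid. After passing to a further finite cover if necessary, it therefore underlies a polarized complex variation of Hodge structure on $X$; see Section~4.2 of \cite{BU}, or Proposition~2.5 of \cite{HZ}. This means that there is a holomorphic, $\Gamma$-equivariant family of decreasing filtrations $F^\bullet(z)$ of $V^\tau$, $z\in\HCn$, such that derivatives of sections of $F^j$ lie in $F^{j-1}$ (Griffiths transversality), and such that a flat Hermitian form is definite of alternating signs on the graded pieces. By Schur's lemma this form is a real multiple of $h^\tau$. The \emph{Hodge indices} are the integers $j$ with $F^j\neq F^{j+1}$. We need to know that there are only two of them.

\begin{prop}\label{period}
Suppose that $\Gamma$ is non-cocompact or that $n=2$. After replacing $h^\tau$ by $-h^\tau$ if necessary, there is a holomorphic map $f:\HCn\longrightarrow D(V^\tau)$ with $f(\gamma z)=\gamma^\tau f(z)$ for all $\gamma\in\Gamma$.
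\end{prop}

\Pf There are at least two Hodge indices since $h^\tau$ is indefinite, and they are consecutive by irreducibility. If they are just $p-1$ and $p$, then we can take $f=F^p$.

Suppose first that $n=2$ and $\Gamma$ is cocompact. The only other possibility is that the Hodge numbers are $(1,1,1)$. Theorem~1.6 of \cite{LS} states that a Zariski-dense representation of a projective fundamental group in ${\rm SL}(3,\C)$, underlying a variation of this type, factors projectively through an orbicurve. Our representation is projectively faithful, so $\Gamma$ would embed in an orbicurve group. This is impossible, as $\Gamma$ has cohomological dimension 4.

Now suppose that $\Gamma$ has a cusp $[e]$, with $e\in V$. Use Siegel coordinates $(\zeta,w)\in\C\times\C^{n-1}$, ${\rm Im}\,\zeta>|w|^2$, with this cusp at infinity. An element $\gamma$ of the stabilizer $\Gamma_\infty$ acts by
$$(\zeta,w)\longmapsto(\zeta+l_\gamma(w),\,w+a_\gamma),$$
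where $l_\gamma$ is an affine function, and the $a_\gamma$ form a lattice in $\C^{n-1}$. We may assume that some vertical translation $T\in\Gamma_\infty$ acts by $\zeta\mapsto\zeta+1$. The map $N=T-1$ has image $Ee$ and kernel $e^\perp$.

Put $W=e^\perp/Ee$ and choose $e'\in V\setminus e^\perp$. The group $\Gamma_\infty$ acts trivially on $W$, and in $V/Ee$ we have $\gamma e'=e'+m_\gamma$ with $m_\gamma\in W$. A linear isomorphism $W\otimes_E\C\simeq\C^{n-1}$ takes $m_\gamma$ to $a_\gamma$, so the $m_\gamma$ span $W$ over $E$. Therefore
\begin{equation}\label{span}
\mbox{the vectors $m_\gamma^\tau$, $\gamma\in\Gamma_\infty$, span $W^\tau$ over $\C$.}
\end{equation}

For the rest of the proof we work in $V^\tau$ and omit the superscripts. We apply Schmid's theorems (\cite{Sch}, (4.12) and (6.16)) to the sum of the variation and its complex conjugate. They show that
$$F_\infty(w)=\lim_{{\rm Im}\,\zeta\to\infty}\exp(-\zeta N)\,F(\zeta,w)$$
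exists, is holomorphic in $w$, and defines a variation of mixed Hodge structure with weight filtration $\C e\subset e^\perp\subset V$. The graded piece $W$ is polarized. If the line $V/e^\perp$ has Hodge index $p$, then the line $\C e$ has Hodge index $p-1$. Equivariance of $F$ gives
$$F_\infty(w+a_\gamma)=\exp(-l_\gamma(w)N)\,\gamma\,F_\infty(w).$$
As $N$ vanishes on $V/\C e$, the filtration $\overline F(w)$ induced on this quotient satisfies $\overline F(w+a_\gamma)=\gamma\overline F(w)$.

The filtration induced on $W$ is a polarized variation of Hodge structure on a compact torus with trivial monodromy. It is therefore constant (\cite{Sch}, (7.22)), and we denote it by $F^\bullet W$. We can now write
$$\overline F^{\,p}(w)=\C\,(e'+u(w))+F^pW$$
for a unique holomorphic map $u:\C^{n-1}\longrightarrow W/F^pW$. By equivariance, $u(w+a_\gamma)=u(w)+m_\gamma$. By transversality, the derivatives of $u$ take values in $F^{p-1}W/F^pW$. Hence every $m_\gamma$ lies in $F^{p-1}W$, and (\ref{span}) gives $F^{p-1}W=W$. Thus all Hodge indices of $F_\infty$, which are those of $F$, are at least $p-1$.

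The same argument applies to the dual variation, whose underlying representation is the one given by the embedding $\overline\tau$. Its top graded piece is dual to $\C e$ and has index $1-p$, so all of its indices are at least $-p$. Hence all Hodge indices of $F$ are at most $p$. \EPf

\subsection{Deligne--Mostow lattices}\label{dm}

This subsection is used only for Theorem~\ref{examples}. Let $\mu=(\mu_1,\dots,\mu_{n+3})$ be rational numbers in $(0,1)$ with sum 2, and let $M$ be the space of $n+3$ distinct ordered points $x_i$ on the projective line, modulo ${\rm PGL}(2,\C)$. Hypergeometric integrals define a multivalued, locally biholomorphic map $w_\mu:M\longrightarrow\HCn$. Its monodromy group $\Gamma_\mu$ preserves a Hermitian lattice over the integers of the field $E$ generated by the $e^{2\pi i\mu_j}$. We need the following facts from \cite{DM}.

\begin{itemize}
\item[(DM1)] (Sections 4, 10 and 11.) Suppose that $(1-\mu_i-\mu_j)^{-1}\in\Z$ whenever $\mu_i+\mu_j<1$. Then $\Gamma_\mu$ is a lattice. The map $w_\mu$ identifies $\Gamma_\mu\backslash\HCn$ with the space $\Qst$ of configurations in which points may coincide as long as their total weight is less than 1. The preimage of a divisor $x_i=x_j$ is a locally finite union of complex hyperplanes, called \emph{mirrors}. The compactification $\Qsst$ of $\Qst$ by its cusps has one extra point for each partition of the $x_i$ into two clusters of weight 1.

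\item[(DM2)] (Section 9.) Suppose that $\theta=1-\mu_i-\mu_j\neq0$, and let $t$ be a local equation for the divisor $x_i=x_j$ at a generic point. In suitable homogeneous coordinates,
$$w_\mu=[\,t^\theta u:y_0:\dots:y_{n-1}\,]$$
with $u,y_0,\dots,y_{n-1}$ holomorphic and $u$ non-vanishing. If $\theta>0$ then $[y_0:\dots:y_{n-1}]$ restricts to a local biholomorphism on $t=0$.

\item[(DM3)] (Section 12.) The automorphism $\tau$ of $E$ which raises roots of unity to the power $r$ takes the monodromy representation for $\mu$ to the one for $\mu'$, where $\mu'_j$ is the fractional part of $r\mu_j$.
\end{itemize}

Suppose that $\mu$ is as in (DM1) and that $\mu'$ also has sum 2. The two monodromy representations have the same kernel, so $f=w_{\mu'}\circ w_\mu^{-1}$ is single-valued on the complement of the mirrors. Being bounded, it extends to a holomorphic map $f:\HCn\longrightarrow\HCn=D(V^\tau)$ as in Proposition~\ref{period}. This is the modular embedding of \cite{CW}.

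The three sets of weights in Theorem~\ref{examples} satisfy the condition in (DM1), and give non-arithmetic lattices with $E=\Q(e^{2\pi i/12})$ and $k=\Q(\sqrt3)$. We use the following conjugates.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
n&12\mu&r&12\mu'\\ \hline
2&(4,4,4,5,7)&7&(4,4,4,11,1)\\
2&(3,3,3,7,8)&5&(3,3,3,11,4)\\
3&(3,3,3,3,7,5)&5&(3,3,3,3,11,1)
\end{array}
\end{equation}

\section{Rational points and cusps}\label{results}

Throughout this section $\Gamma$ is as in the conventions of Section~\ref{lattices}, and $f$ is any holomorphic equivariant map $\HCn\longrightarrow D(V^\tau)$. The argument has three steps. (1) The height of a rational point does not increase as we move towards it. (2) If the point is not a cusp, this forces it to be a loxodromic fixed point, and forces equality in the Schwarz lemma along the axis. (3) The complex line containing this axis projects to an arithmetic curve.

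\subsection{Heights and special lines}

For $z\in\HCn$ and $v\in V$, define the \emph{height}
$$\Ht_z(v)=|v|_z\cdot|v^\tau|_{f(z)}.$$
We define $\Ht_z$ on $\bigwedge^2V$ by the same formula, using the induced norms. For $\gamma\in\Gamma$ and $u\in E$ we have
\begin{equation}\label{invariance}
\Ht_{\gamma z}(\gamma v)=\Ht_z(v),\qquad \Ht_z(uv)=|u|\,|\tau(u)|\,\Ht_z(v).
\end{equation}
Since $[k:\Q]=2$, we have $|u|\,|\tau(u)|=N_{E/\Q}(u)^{1/2}$. In particular the height is unchanged when $v$ is multiplied by a unit.

\begin{lem}\label{northcott}
Let $K\subset\HCn$ be compact and let $C>0$. Only finitely many $E$-lines of $V$ contain a non-zero $v\in\Lambda$ with $\Ht_z(v)\leqslant C$ for some $z\in K$. The same holds for $\bigwedge^2\Lambda\subset\bigwedge^2V$.
\end{lem}

\Pf The norms $|\cdot|_z$ and $|\cdot|_{f(z)}$, $z\in K$, are uniformly equivalent to fixed norms. Multiplying $v$ by a suitable power of a fundamental unit of $k$, we can make the ratio $|v|/|v^\tau|$ lie in a fixed compact subset of $(0,\infty)$. Then both $|v|$ and $|v^\tau|$ are bounded. But $v\mapsto(v,v^\tau)$ embeds $\Lambda$ as a discrete subgroup of $(V\otimes_E\C)\times V^\tau$. The proof for $\bigwedge^2\Lambda$ is identical. \EPf

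\begin{lem}\label{monotone}
Let $v\in V$ be a non-zero null vector. If $z'$ lies on the ray from $z$ to $[v]$, then $\Ht_{z'}(v)\leqslant\Ht_z(v)$.
\end{lem}

\Pf By (\ref{decay}), $|v|^2$ is multiplied by exactly $e^{-d(z,z')}$. By Lemma~\ref{schwarz}, applied on the complex line containing the ray, $|v^\tau|^2$ is multiplied by at most $e^{d(z,z')}$. \EPf

This is the step that fails for trace fields of larger degree, where several conjugates can grow at once.

\begin{dfn}
A complex line $\Delta\subset\HCn$ is \emph{special} if $\Delta=D(P\otimes_E\C)$ for an $E$-plane $P\subset V$ such that $P^\tau$ has signature $(1,1)$,
$$f(y)=(f(y)\cap P^\tau)\oplus(f(y)\cap (P^\tau)^\perp)\quad\mbox{for all } y\in\Delta,$$
and $y\mapsto f(y)\cap P^\tau$ is a biholomorphism from $\Delta$ to $D(P^\tau)$.
\end{dfn}

\begin{prop}\label{descent}
A rational point which is not a cusp is fixed by a loxodromic element of $\Gamma$, whose axis lies in a special line.
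\end{prop}

\Pf Let $\xi=[v]$ be such a point, with $v\in\Lambda$, and let $z(t)$, $t\geqslant0$, be a geodesic ray ending at $\xi$. A ray which eventually avoids the thick part stays in a single horoball, and so ends at a cusp. Hence there are a compact set $K$, times $t_j\to\infty$ and elements $\gamma_j\in\Gamma$ with $z_j=\gamma_j^{-1}z(t_j)\in K$. Since $z(t_j)$ leaves every compact set, we may assume that the $\gamma_j$ are distinct. By (\ref{invariance}) and Lemma~\ref{monotone},
$$\Ht_{z_j}(\gamma_j^{-1}v)=\Ht_{z(t_j)}(v)\leqslant\Ht_{z(0)}(v).$$
By Lemma~\ref{northcott}, the points $\gamma_j^{-1}\xi$ take finitely many values. So $\gamma=\gamma_j\gamma_i^{-1}$ fixes $\xi$ for some $i\neq j$. This element is non-trivial, it is not elliptic because $\Gamma$ is torsion-free, and it is not parabolic because $\xi$ is not a cusp. Thus $\gamma$ is loxodromic.

Write $\gamma v=uv$. Then $u\in E$ is a unit, because $\gamma$ preserves $\Lambda$. Also $|u|\neq1$, and therefore $|\tau(u)|=|u|^{-1}\neq1$. The second fixed point of $\gamma$ is the eigenline for the simple eigenvalue $\overline u^{-1}\in E$, so it is spanned by a vector $v'\in V$. Put $P=Ev+Ev'$ and $\Delta=D(P\otimes_E\C)$. This is the complex line containing the axis of $\gamma$.

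By (\ref{invariance}), $\Ht_{\gamma z}(v)=\Ht_z(u^{-1}v)=\Ht_z(v)$. So the function $z\mapsto\Ht_z(v)$ is periodic along the axis. It is also monotone there by Lemma~\ref{monotone}, hence constant. In view of (\ref{decay}), equality holds in Lemma~\ref{schwarz} for $f|_\Delta$ and $v^\tau$. Let $\Pi\subset V^\tau$ be the plane given by that lemma. It remains to show that $\Pi=P^\tau$.

The plane $\Pi$ is spanned by the components of $v^\tau$ with respect to $f(y)$, for any $y\in\Delta$. Since $\gamma$ preserves $\Delta$ and $\gamma^\tau$ preserves the line $\C v^\tau$, it follows that $\gamma^\tau$ preserves $\Pi$. It acts on $\Pi$ as an element of ${\rm U}(1,1)$ with an eigenvalue $\tau(u)$ of modulus different from 1. Its other eigenvalue on $\Pi$ is then $\overline{\tau(u)}^{-1}=\tau(\overline u^{-1})$. This is a simple eigenvalue of $\gamma^\tau$ on $V^\tau$, with eigenvector $(v')^\tau$. Therefore $\Pi=P^\tau$. \EPf

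\begin{prop}\label{special}
A special line $\Delta$ projects to a properly immersed curve in $X$. Its stabilizer $\Gamma_\Delta$ acts on it as an arithmetic Fuchsian lattice with trace field $\Q$.
\end{prop}

\Pf Let $P$ be the corresponding plane. Choose a basis $v_1,v_2\in\Lambda$ of $P$ and put $\omega=v_1\wedge v_2$. For $y\in\Delta$, the inner product of $|\cdot|_y$ on $P\otimes_E\C$ is obtained from $h$ by changing the sign on one vector of an orthogonal basis. Hence $|\omega|^2_y=|\det h(v_i,v_j)|$. Because $f(y)$ splits along $P^\tau$, we likewise have $|\omega^\tau|^2_{f(y)}=|\tau(\det h(v_i,v_j))|$. Thus $\Ht_y(\omega)$ is equal to a constant $C$ on all of $\Delta$.

If a translate $\gamma\Delta$ meets a compact set $K$ at a point $z$, then $\Ht_z(\gamma\omega)=C$. By Lemma~\ref{northcott} there are finitely many possibilities for the line $E\gamma\omega$, and so for $\gamma\Delta$. It follows that the map $\Gamma_\Delta\backslash\Delta\longrightarrow X$ is proper.

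In particular $\Gamma_\Delta$ acts cocompactly on the intersection of $\Delta$ with the thick part. Every horoball of our family which meets $\Delta$ also meets this intersection, so these horoballs fall into finitely many $\Gamma_\Delta$-orbits. Each of them meets $\Delta$ either in a compact set or, if its base point is in $\partial_\infty\Delta$, in a horodisk preserved by a vertical translation of $\Gamma_\Delta$. Therefore $\Gamma_\Delta\backslash\Delta$ has finite area.

For $\delta\in\Gamma_\Delta$ put $c(\delta)={\rm Tr}(\delta|_P)^2/\det(\delta|_P)$. This is the squared trace of the element of ${\rm PSL}(2,\R)$ by which $\delta$ acts on $\Delta$. It is real and lies in $E$, so it lies in $k$. It is an algebraic integer because $\delta$ preserves $P\cap\Lambda$. The biholomorphism $\Delta\longrightarrow D(P^\tau)$ conjugates the action of $\delta$ to that of $\delta^\tau$, so $\tau(c(\delta))=c(\delta)$. Hence $c(\delta)\in\Z$ for all $\delta$. By Takeuchi's criterion \cite{T}, a Fuchsian lattice whose squared traces are rational integers is arithmetic, with trace field $\Q$. \EPf

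\subsection{Cusps of lattices with quadratic trace field}

We can now prove the two general theorems.

\begin{repthm}{cusped}
\cuspedthm
\end{repthm}

\Pf The map $f$ exists by Proposition~\ref{period}, and the first assertion follows from Proposition~\ref{descent}.

Call the image in $X$ of a special line a \emph{special curve}. We claim that the special curves contained in a finite-volume complex totally geodesic submanifold $Y$ of $X$ lie in finitely many arithmetic ones. We argue by induction on $\dim Y$. If $Y$ is arithmetic there is nothing to prove. If $Y$ is a non-arithmetic curve, it is not special, by Proposition~\ref{special}. If $Y$ is non-arithmetic of dimension at least 2, then each special curve in $Y$ lies in one of the finitely many maximal submanifolds given by Theorem~\ref{finite}, and the inductive hypothesis applies to those.

Taking $Y=X$, we obtain complex subspaces $B_1,\dots,B_m$ whose stabilizers $\Gamma_i$ act on them as arithmetic lattices, and whose translates contain all special lines. They are proper since $\Gamma$ is non-arithmetic. After discarding some of them we may assume that each $B_i$ contains a special line, say $D(P_i\otimes_E\C)$.

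We check that the lattice acting on $B_i$ has trace field $\Q$. If $B_i$ is a line, this is Proposition~\ref{special}. Otherwise, by Borel density, the linear span of $B_i$ is spanned by the $\Gamma_i$-translates of $P_i$, so it comes from an $E$-subspace $U_i\subset V$. The trace field is therefore contained in $k$. If it were equal to $k$, the associated $k$-group would be $\SU(U_i)$, and $U_i^\tau$ would be definite by Theorem~\ref{integral}. But $U_i^\tau$ contains the indefinite plane $P_i^\tau$.

By Proposition~\ref{descent}, a rational point lying on no translate of any $\partial_\infty B_i$ is a cusp. A point of $\partial_\infty B_i$ is a cusp of $\Gamma$ if and only if it is a cusp of $\Gamma_i$, because the vertical translations at such a point preserve $B_i$. Finally, the cusps of an arithmetic lattice with trace field $\Q$ are its $\Q$-rational points \cite{Bo}. \EPf

\begin{repthm}{compact}
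\compactthm
\end{repthm}

\Pf The map $v\mapsto h(v,v)$ is a quadratic form in 6 variables over $k$, and it is indefinite at both real places. It is isotropic by the Hasse--Minkowski theorem. So rational points exist, and they are dense in $\partial_\infty\HCd$ by stereographic projection from one of them. None of them is a cusp, as $\Gamma$ is cocompact.

The map $f$ exists by Proposition~\ref{period}. By Proposition~\ref{descent}, each rational point is an endpoint of the axis of a loxodromic element, and this axis lies in a special line. By Proposition~\ref{special}, special lines project to closed arithmetic curves with trace field $\Q$. There are finitely many of these by Theorem~\ref{finite}. \EPf

The hypothesis $n=2$ was used only to produce $f$ and to make curves maximal. The proof shows that a cocompact non-arithmetic lattice of the first type with quadratic trace field, in any dimension, contains such a curve as soon as it admits a map $f$ as in Proposition~\ref{period}.

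\subsection{Cusps of three Deligne--Mostow lattices}

To find the special lines in examples we use the Jacobian of $f$.

\begin{lem}\label{jacobian}
Suppose that $D(V^\tau)\simeq\HCn$, and let $\Delta$ be a special line. Then the Jacobian of $f$ either vanishes identically on $\Delta$ or has no zero on $\Delta$.
\end{lem}

\Pf Let $J$ be the modulus of the Jacobian, measured with the invariant metrics on the source and the target. It is $\Gamma$-invariant, and $J\leqslant1$ because holomorphic maps between balls do not increase distances. Choose unit ball coordinates on both sides in which $\Delta$ is the first coordinate disk and $f(z,0)=(z,0)$. The invariant volume forms have the same density at corresponding points of this disk, so $J(z,0)$ is the modulus of the holomorphic function $\det df(z,0)$. Hence $J$ descends to a bounded subharmonic function on $\Gamma_\Delta\backslash\Delta$. By Proposition~\ref{special} this is a compact Riemann surface with finitely many punctures, so $J$ is constant on it. \EPf

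\begin{repthm}{examples}
\dmthm
\end{repthm}

\Pf We use the map $f=w_{\mu'}\circ w_\mu^{-1}$ of Section~\ref{dm}, with $\mu'$ as in (\ref{table}). In each case $\mu_{n+2}+\mu_{n+3}\geqslant1$, so $x_{n+2}\neq x_{n+3}$ on $\Qst$. Let $R_1\subset\Qst$ be the union of the divisors $x_i=x_{n+2}$, and $R_2$ the union of the divisors $x_i=x_{n+3}$, for $i\leqslant n+1$. Put $R=R_1\cup R_2$.

In the second case $\Qst$ is compact. In the other two it has one cusp, where $x_1,\dots,x_{n+1}$ form one cluster and $x_{n+2},x_{n+3}$ form the other. This point is not in the closure of $R$. Hence no mirror over $R_2$ has a cusp of $\Gamma_\mu$ on its boundary, which proves one implication.

For the converse we first locate the zeros of the Jacobian of $f$. It has none over $M$, where $w_\mu$ and $w_{\mu'}$ are both locally biholomorphic. Along each mirror we compare the exponents $\theta$ and $\theta'$ given by (DM2) for $\mu$ and $\mu'$.
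\begin{itemize}
\item Over $x_i=x_j$ with $i,j\leqslant n+1$ we have $\theta'=\theta>0$. So $f$ is a local biholomorphism at a generic point of the mirror.
\item Over $R_1$ we have $\theta'<0$. So $f$ is constant on each mirror.
\item Over $R_2$ we have $\theta'/\theta=7$, $5$ and $2$ respectively. So $f$ is ramified along each mirror.
\end{itemize}
The zero set of the Jacobian has pure codimension one, so it is exactly the preimage of $R$.

Now let $\xi$ be a rational point which is not a cusp. By Proposition~\ref{descent}, $\xi\in\partial_\infty\Delta$ for a special line $\Delta$. By Proposition~\ref{special}, the image of $\Delta$ is a closed subset $Y$ of $\Qst$. We claim that $Y$ meets $R$. Normalize $x_{n+2}=0$ and $x_{n+3}=\infty$. The ratios $x_i/x_j$ with $i,j\leqslant n+1$ are holomorphic functions on $\Qst\setminus R$. They separate points, and they tend to 1 at the cusp if there is one. If $Y$ missed $R$, its closure would be a compact subset of $\Qsst\setminus R$. The ratios would then be bounded holomorphic functions on the punctured compact Riemann surface $\Gamma_\Delta\backslash\Delta$, hence constant. This is absurd, and proves the claim.

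So the Jacobian of $f$ vanishes at some point of $\Delta$, and by Lemma~\ref{jacobian} it vanishes on all of $\Delta$. Therefore $\Delta$ is contained in a mirror over $R$. As $f$ is injective on $\Delta$, this mirror does not lie over $R_1$. It lies over $R_2$, and $\xi$ is on its boundary. \EPf

In the three-dimensional example, a mirror over $R_2$ comes from a 3-dimensional $E$-subspace $U\subset V$. Since $\theta'>0$, the map $f$ sends it into a mirror $D(U^\tau)$ of the target, so $U$ is indefinite at both places. By the Hasse--Minkowski theorem its boundary contains rational points. None of these is a cusp, as we claimed in the introduction.

\end{document}
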